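\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand\Re{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Gin}{\mathrm{Gin}_{\R}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}
\newcommand{\nr}[1]{\|#1\|_{R}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
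\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Non-symmetric Laplacian random matrices]{A Ginibre--Poisson transition for non-symmetric Laplacian random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an $n\times n$ matrix with iid real, centered, sub-Gaussian entries of variance $1/n$, and let $D$ be the diagonal matrix of its row sums. After centering and scaling, the generator of a Markov chain with iid jump rates and the Laplacian of a dense random digraph both have the form $D-A$. We show that the local spectral statistics of $D-A$ at a real energy $E$ change sharply at $|E|=\sqrt{\log n}$. If $E^2-\log n\to-\infty$, the eigenvalues near $E$ converge to the real Ginibre point process and their eigenvectors are delocalized. If $E^2-\log n\to+\infty$, they are real, they converge to a Poisson process, and each eigenvector concentrates on one coordinate. As a corollary, the spectral gap of the chain has Gumbel fluctuations. The proof exposes the rows of the matrix in blocks. It uses no resolvent local law, no moment matching and no added Gaussian component.
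\end{abstract}

\maketitle

\section{Introduction}

The spectrum of the Laplacian of a symmetric random matrix is well understood in its center and at its extremes. The empirical distribution converges to the free convolution of the semicircle and Gaussian laws \cite{BDJ}. At bounded energies the local statistics are those of the Gaussian orthogonal ensemble \cite{HL}. Campbell, Luh and O'Rourke proved that the largest eigenvalues form a Poisson process, first for Gaussian entries \cite{CLO1} and then for sub-Gaussian entries \cite{CLO2}.

Symmetry makes the associated random walk reversible, and a typical Markov chain is not reversible. This paper concerns the model without symmetry.

\begin{definition}
Let $\xi$ be a real sub-Gaussian random variable with $\E\xi=0$ and $\E\xi^2=1$. An \emph{iid matrix} with atom variable $\xi$ is an $n\times n$ matrix $A=(a_{ij})$ whose entries are independent copies of $\xi/\sqrt n$. Its \emph{Laplacian} is
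\[
L=D-A,\qquad D=\diag(d_1,\dots,d_n),\qquad d_i=\sum_{j=1}^na_{ij}.
\]
\end{definition}

\begin{remark}
The entries $a_{ii}$ cancel in $L$, so their distribution plays no role. The all-ones vector $\one$ satisfies $L\one=0$. We write $\lambda_1,\dots,\lambda_{n-1}$ for the remaining eigenvalues, that is, the eigenvalues of $L$ on $\C^n/\C\one$, in order of decreasing real part.
\end{remark}

Bordenave, Caputo and Chafa\"i \cite{BCC} proved that the empirical spectral distribution of $L$ converges to the Brown measure of the free sum of a circular element and a real Gaussian. Its support is a spindle that contains the whole real line. They also bounded the real parts of the eigenvalues by $(1+o(1))\sqrt{2\log n}$, which gives a lower bound on the spectral gap of the chain. Numerical studies of random generators indicate Ginibre correlations in the bulk and extreme value statistics for the gap \cite{Timm,NDH}. To our knowledge, neither has been proved.

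For $A$ itself, universality in the bulk was proved under four matching moments by Tao and Vu \cite{TV2}. The matching condition was removed by Maltsev and Osman \cite{MO}, Osman \cite{Osman}, and Dubova and Yang \cite{DY}. For deterministic deformations we refer to \cite{ASS,CCEJ}, and for eigenvectors of adjacency matrices of sparse digraphs to \cite{AT}. These results do not apply to $L$, since $D$ is a function of $A$ and its norm is unbounded.

We determine the local statistics of $L$ along the real axis, from the center of the spectrum to its ends, except in two windows of width $(\log n)^{-1/2}$. In these windows the spectrum changes from two-dimensional to one-dimensional and the eigenvectors localize. A spectrum with a complex center and real tails also occurs in the one-dimensional Hatano--Nelson model \cite{GK}. For localization transitions in Hermitian mean-field models, see \cite{ADK,CEH}.

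\subsection{Main results}
Let $\varphi$ be the standard Gaussian density. For $E\in\R$, define $w=w(E)\in(0,1)$ and $\gamma(E)>0$ by
\begin{equation}\label{eq:gamma}
\int\frac{\varphi}{q}\,\dd x=1,\qquad
\gamma(E)=w^2\int\frac{\varphi}{q^2}\,\dd x+\frac{\big(\int(x-E)\varphi q^{-2}\,\dd x\big)^2}{\int\varphi q^{-2}\,\dd x},
\end{equation}
where $q(x)=(x-E)^2+w^2$. Here $w(E)$ is the half-width at $E$ of the spindle of \cite{BCC}, and $\gamma(E)/\pi$ is the limiting density there. As $|E|\to\infty$, we have $w\sim\pi\varphi(E)$ and $\gamma\to1/2$.

The \emph{real Ginibre process} $\Gin$ is the limit in distribution, as $k\to\infty$, of the eigenvalue process of a $k\times k$ matrix with independent standard real Gaussian entries. It is a Pfaffian point process on $\C$ with both real and non-real points \cite{FN,BS,FM}. Convergence of point processes refers to the vague topology. In the three theorems below, $L$ is the Laplacian of an iid matrix with a fixed atom variable, and eigenvectors are right eigenvectors of Euclidean norm one.

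\begin{theorem}[Ginibre phase]\label{thm:gin}
Let $E=E_n$ be real with $E^2-\log n\to-\infty$. Then
\[
\sum_{j=1}^{n-1}\delta_{\sqrt{n\gamma(E)}\,(\lambda_j-E)}
\]
converges in distribution to $\Gin$. For each fixed $R$, the maximum of $\|u\|_\infty$ over all eigenvectors $u$ with eigenvalue within $R/\sqrt n$ of $E$ tends to zero in probability.
\end{theorem}

Theorem \ref{thm:gin} includes every fixed $E\in\R$. For the other side of the transition, put
\[
a_n=\sqrt{2\log n},\qquad b_n=a_n-\frac{\log\log n+\log(4\pi)}{2a_n}.
\]

\begin{theorem}[Poisson phase]\label{thm:poi}
Let $E=E_n$ be real with $E^2-\log n\to+\infty$ and $a_n(b_n-|E|)\to+\infty$. Then
\[
\sum_{j=1}^{n-1}\delta_{n\varphi(E)(\lambda_j-E)}
\]
converges in distribution, as a point process on $\C$, to the Poisson process of unit intensity on $\R$. For fixed $R,\eta>0$, with probability tending to one, every eigenvalue within $R/(n\varphi(E))$ of $E$ is real and simple, and its eigenvector satisfies $\|u\|_\infty\ge1-\eta$.
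\end{theorem}

\begin{theorem}[Extreme eigenvalues]\label{thm:edge}
Fix $k\ge1$, and let $d_{(1)}\ge d_{(2)}\ge\cdots$ be the ordered row sums. With probability tending to one, $\lambda_1,\dots,\lambda_k$ are real and simple, and $a_n(\lambda_j-d_{(j)})\to0$ in probability for $j\le k$. Consequently, $\sum_j\delta_{a_n(\Re\lambda_j-b_n)}$ converges in distribution to the Poisson process with intensity $e^{-x}\dd x$, and
\[
\P\big(a_n(\Re\lambda_1-b_n)\le x\big)\to\exp(-e^{-x}),\qquad x\in\R.
\]
\end{theorem}

In the symmetric model the centering is $b_n+1/a_n$ \cite{CLO2}. The shift by $1/a_n$ is absent here.

\begin{remark}
We do not treat the critical window $E^2=\log n+O(1)$, nor reference points away from the real axis. At non-real points inside the spindle one expects the complex Ginibre process. Our proof needs rows whose sums are close to the reference point, and these exist only near the real axis.
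\end{remark}

A nonzero mean of the entries only shifts the nontrivial eigenvalues, so the theorems describe Markov generators.

\begin{corollary}[Spectral gap]
Let $Q_n$ be the generator of the Markov chain on $n$ states whose jump rates are independent copies of a sub-Gaussian variable $r\ge0$ with mean $\bar r$ and variance $\sigma^2>0$. Let $g_n$ be the smallest real part of a nontrivial eigenvalue of $-Q_n$. Then
\[
\P\Big(a_n\Big[\frac{\bar rn-g_n}{\sigma\sqrt n}-b_n\Big]\le x\Big)\to\exp(-e^{-x}),\qquad x\in\R.
\]
This applies to the Laplacian of the directed Erd\H{o}s--R\'enyi graph with fixed edge probability $p\in(0,1)$, for which $\bar r=p$ and $\sigma^2=p(1-p)$.
\end{corollary}

\begin{proof}
With the atom variable $\xi=(\bar r-r)/\sigma$, we have $-Q_n=\bar r(nI-\one\one^\tp)-\sigma\sqrt n\,L$. The matrix $\one\one^\tp$ acts as zero on $\C^n/\C\one$. The nontrivial eigenvalues of $-Q_n$ are therefore $\bar rn-\sigma\sqrt n\,\lambda_j$, and Theorem \ref{thm:edge} applies.
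\end{proof}

\subsection{Overview}
We condition on the multiset of entries of each row. This fixes $D$ and leaves the rows independent, and the second moment of the characteristic polynomial can then be computed exactly. Theorems \ref{thm:poi} and \ref{thm:edge} follow from this formula and Rouch\'e's theorem. The idea of locating eigenvalues through such a second moment is taken from Bordenave, Chafa\"i and Garc\'ia-Zelada \cite{BCG}.

For Theorem \ref{thm:gin}, we set aside the $k$ rows whose sums are closest to $E$. The other rows have a $k$-dimensional kernel, which depends analytically on the spectral parameter. The eigenvalues near $E$ are the zeros of the $k\times k$ determinant obtained by restricting the remaining rows to this kernel. The proof has three steps.
\begin{enumerate}
\item[Step 1:] For $k=\eps nw^2$, we compare a Gram determinant with its expectation. This shows that the derivative of the kernel has small operator norm, and squared Hilbert--Schmidt norm close to $\gamma(E)$.
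\item[Step 2:] We expose the rows in small blocks until $k$ is a large constant. Both properties are almost conserved, and the kernel becomes delocalized.
\item[Step 3:] By delocalization, the last $k$ rows may be replaced by Gaussian rows. The zeros of the resulting determinant are close in law to $\Gin$.
\end{enumerate}
The reduction to a small, nearly Gaussian matrix is in the spirit of the work of Tao and Vu on the least singular value \cite{TV1}. Exposing a determinant row by row is classical, see \cite{NV}. Step 1 uses distances of blocks of rows as in Rudelson and Vershynin \cite{RV}. Determinants of Gaussian analytic matrices were studied by Krishnapur \cite{Kri}.

Sections \ref{sec:notation} and \ref{sec:tools} contain the notation and the general tools, and Section \ref{sec:D} treats the row sums. Theorems \ref{thm:poi} and \ref{thm:edge} are proved in Section \ref{sec:poi}, and Theorem \ref{thm:gin} in Section \ref{sec:gin}.

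\section{Notation}\label{sec:notation}

We write $[n]=\{1,\dots,n\}$, $e_i$ for the standard basis vectors, $\|\cdot\|$ for the Euclidean and operator norms, and $\hs{\cdot}$ for the Hilbert--Schmidt norm. The pairing $v\cdot v'=v^\tp v'$ is bilinear, also for complex vectors. The pseudoinverse of $B$ is $B^+$. The submatrix of $F$ with rows in $J$ is $F_J$, and $F_i$ is the $i$-th row. The positive constants $c,C$ may depend on $\xi$. An event holds \emph{with high probability} if its probability tends to one.

Let $\cH=\one^\perp\subset\R^n$, let $\cH_\C$ be its complexification, and let $\Pi$ be the orthogonal projection onto $\cH$. Put $x_i=\sqrt n\,\Pi A^\tp e_i$. Let $\cF$ be the $\sigma$-algebra generated by the multisets $\{a_{i1},\dots,a_{in}\}$, $i\in[n]$. Given $\cF$, the $d_i$ are known and the $x_i$ are independent uniformly random rearrangements of fixed vectors. They have mean zero and covariance $\sigma_i^2\Pi$, where $\sigma_i^2=\|x_i\|^2/(n-1)$. By fourth and higher moment bounds for iid sums, with high probability
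\begin{equation}\label{eq:good}
\max_i\frac1n\sum_{a=1}^ne^{x_{ia}^2/C}\le C,\qquad \max_i|\sigma_i^2-1|\le n^{-1/3},\qquad \sum_id_i^2\le2n.
\end{equation}
Also $\|A\|\le C$ with high probability \cite[Theorem 4.4.5]{Ver}. Except in statements about the row sums alone, probabilities and expectations are conditional on $\cF$, and \eqref{eq:good} is assumed.

We write the spectral parameter as $z=E+\zeta/\sqrt n$ and define
\[
\mu_i=\sqrt n\,(d_i-E),\qquad \rho_i(\zeta)=x_i-(\mu_i-\zeta)\Pi e_i .
\]
Then $\rho_i(\zeta)\cdot v=-\sqrt n\,((L-z)v)_i$ for $v\in\cH_\C$. For $I\subset[n]$ and $i_0\in I$, let
\begin{gather*}
\cN_I(\zeta)=\{v\in\cH_\C:\ \rho_j(\zeta)\cdot v\text{ is the same for all }j\in I\},\\
\Omega_I(\zeta)=\bigwedge_{j\in I\setminus\{i_0\}}(\rho_j-\rho_{i_0}),\qquad V_I(\zeta)=\|\Omega_I(\zeta)\|^2,\qquad Z_I(\zeta)=\E V_I(\zeta).
\end{gather*}
Up to sign, $\Omega_I$ does not depend on $i_0$. The Gram determinant $V_I$ satisfies
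\begin{equation}\label{eq:height}
V_I=V_{I\setminus\{j\}}\,\dist\big(\rho_j,\ \text{affine hull of }\{\rho_l:l\in I\setminus\{j\}\}\big)^2 .
\end{equation}
The scalar $\Omega_{[n]}$ is a nonzero constant multiple of $\prod_j(\lambda_j-z)$. We also put
\[
S_I(\zeta)=\sum_{j\in I}\frac1{|\mu_j-\zeta|^2},\qquad \Sigma_I(\zeta)=\sum_{j\in I}\frac1{\mu_j-\zeta}.
\]

Finally, for $R\ge1$ and a matrix-valued power series $U(\zeta)=\sum_lU^{[l]}\zeta^l$ with real coefficients, define the Hilbert norm
\[
\nr{U}^2=\sum_{l\ge0}(1+l)^2R^{2l}\hs{U^{[l]}}^2 .
\]
By the Cauchy--Schwarz and Young inequalities, $\sup_{|\zeta|\le R}\hs{U(\zeta)}\le C\nr U$ and $\nr{UU'}\le C\nr U\nr{U'}$. Multiplication by a constant matrix $B$ increases $\nr{\cdot}$ by at most the factor $\|B\|$.

\section{Tools}\label{sec:tools}

The first two lemmas show that a rearranged row behaves much like a row with independent entries.

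\begin{lemma}\label{lem:perm}
Let $x=x_i$. For every $v\in\R^n$, every $n\times n$ matrix $Q$ and every $p\ge2$,
\[
\|v\cdot x\|_{\psi_2}\le C\|v\|,\qquad \|x^\tp Qx-\sigma_i^2\tr\Pi Q\|_{L^p}\le C_p\hs Q,
\]
where $\|\cdot\|_{\psi_2}$ is the sub-Gaussian norm. If $0\ne v\in\cH$, the Kolmogorov distance from $v\cdot x/(\sigma_i\|v\|)$ to the standard Gaussian law is at most $C\|v\|_\infty/\|v\|$.
\end{lemma}

\begin{proof}
Write $x_a=y_{\pi(a)}$, with $y$ fixed and $\pi$ a uniform permutation. Generate $\pi$ as follows. Draw iid uniform labels $U_1,\dots,U_n\in[n]$. For each label that occurs, keep it at one uniformly chosen position where it occurs, and distribute the unused labels at random over the other positions. Given $\pi$, by symmetry, $U_a=\pi(a)$ with a probability $p_n\ge1-1/e$, and otherwise $U_a$ is uniform over the other labels. Since $\sum_ay_a=0$,
\[
\E[y_{U_a}\mid\pi]=\Big(p_n-\frac{1-p_n}{n-1}\Big)x_a .
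\]
By Jensen's inequality, the first bound follows from the same bound for the independent sub-Gaussian variables $y_{U_a}$.

For a function $f$ on the symmetric group, put $|\nabla f|^2=n^{-1}\sum_{a,b}|f(\pi\circ(a\,b))-f(\pi)|^2$. The spectral gap for random transpositions \cite{DS} gives $\operatorname{Var}f\le\E|\nabla f|^2$. Applying this to $|f-\E f|^{p/2}$ for $p=4,8,\dots$ gives $\|f-\E f\|_{L^p}\le C_p\|\nabla f\|_{L^p}$. We may assume that $Q$ is real and symmetric. A transposition changes $x^\tp Qx$ by
\[
-2(x_a-x_b)\big((Qx)_a-(Qx)_b\big)+(x_a-x_b)^2(Q_{aa}+Q_{bb}-2Q_{ab}).
\]
By the first bound and H\"older's inequality, this has $L^p$ norm at most $C_p(\|Q_a\|+\|Q_b\|)$. Minkowski's inequality gives the second bound. The last claim is Bolthausen's bound in the combinatorial central limit theorem \cite{Bol}, since $n^{-1}\sum_a|y_a|^3\le C$.
\end{proof}

\begin{lemma}\label{lem:gram}
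Let $N$ be a fixed $n\times k$ matrix with orthonormal columns in $\cH$, and let $k^{9/10}\le m\le k$. Let $X$ be a matrix whose rows are at most $m$ distinct vectors $x_i^\tp$. With probability $1-O(1/m)$,
\[
\|XNN^\tp X^\tp-kI\|\le C\sqrt{mk}.
\]
\end{lemma}

\begin{proof}
Put $G=XN$. The diagonal entries of $GG^\tp$ are controlled by Lemma \ref{lem:perm} with $p=4$ and a union bound. Averaging over a random set $J$ of rows shows that the off-diagonal part has norm at most $4\max_J\|G_JG_{J^c}^\tp\|$. The rows of $G$ are independent, centered and sub-Gaussian. A net argument therefore gives $\|G\|\le C\sqrt k$ with probability $1-e^{-k}$. Given $G_{J^c}$, a net argument in dimension $m$ gives $\|G_JG_{J^c}^\tp\|\le C\sqrt m\,\|G_{J^c}\|$ with probability $1-e^{-2m}$. Take a union bound over $J$.
\end{proof}

\subsection{The second moment}

\begin{lemma}\label{lem:second}
Let $|I|=n-k\ge1$. Then
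\begin{equation}\label{eq:sum}
Z_I=\sum_{\emptyset\ne J\subset I}\frac{(k+t)!}{n\,k!}\prod_{j\in I\setminus J}\sigma_j^2\prod_{j\in J}|\mu_j-\zeta|^2\,\big((k+t)S_J+|\Sigma_J|^2\big),\qquad t=|I\setminus J|,
\end{equation}
and the term $J=I$ equals $\|\E\Omega_I\|^2$. Equivalently, with $q_j=|\mu_j-\zeta|^2+u\sigma_j^2$,
\begin{equation}\label{eq:int}
\begin{gathered}
Z_I=\frac1{n\,k!}\int_0^\infty u^ke^{-u}\beta_I(u)\prod_{j\in I}q_j\,\dd u,\\
\beta_I(u)=\sum_{j\in I}\frac u{q_j}+\Big|\sum_{j\in I}\frac{\mu_j-\zeta}{q_j}\Big|^2-\sum_{j\in I}\frac{|\mu_j-\zeta|^2}{q_j^2}.
\end{gathered}
\end{equation}
If $k\le1$, $S_I\le1/4$ and $|\Sigma_I|\ge1$, then
\begin{equation}\label{eq:var}
\E\|\Omega_I-\E\Omega_I\|^2\le CS_I\|\E\Omega_I\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The multivector $\Omega_I$ is affine in each $\rho_j$, and
\[
\Omega_I=\sum_{\emptyset\ne J\subset I}\pm\Big(\bigwedge_{j\in I\setminus J}x_j\Big)\wedge\E\Omega_J .
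\]
The terms are orthogonal in $L^2$, since the $x_j$ are independent and centered. For a fixed $l$-vector $\omega$ on $\cH_\C$, we have $\E\|x_j\wedge\omega\|^2=\sigma_j^2(n-1-l)\|\omega\|^2$. The term indexed by $J$ thus has squared norm $\frac{(k+t)!}{k!}\prod_{I\setminus J}\sigma_j^2\,\|\E\Omega_J\|^2$.

The differences of the points $(\mu_j-\zeta)e_j$, $j\in J$, have Gram determinant $S_J\prod_J|\mu_j-\zeta|^2$. They span the space $\{v\in\C^J:\sum_Jv_j/(\mu_j-\zeta)=0\}$. The projection of $\one/\sqrt n$ onto this space has squared norm $(|J|-|\Sigma_J|^2/S_J)/n$, and applying $\Pi$ multiplies the Gram determinant by one minus this number. Since $n-|J|=k+t$, we obtain \eqref{eq:sum}.

For \eqref{eq:int}, separate the diagonal terms of $|\Sigma_J|^2$, use $l!=\int_0^\infty u^le^{-u}\dd u$, and sum over $J$. For \eqref{eq:var}, note that $(k+t)S_J+|\Sigma_J|^2\le Ct^2|\Sigma_I|^2$ when $t\ge1$. The terms of \eqref{eq:sum} with a given $t\ge1$ therefore add up to at most $Ct^3(2S_I)^t$ times the term with $t=0$.
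\end{proof}

\subsection{The Gaussian case}

\begin{lemma}\label{lem:gauss}
Let $T=T_k$ be a power series with real matrix coefficients having $k$ columns, with $T(0)=0$. Put $\Gamma=(T^{[1]})^\tp T^{[1]}$. Suppose that, as $k\to\infty$,
\[
\nr{T-\zeta T^{[1]}}\to0,\qquad \|\Gamma\|\to0,\qquad \tr\Gamma\to\gamma>0 .
\]
Let $G_0$ and $G$ be independent standard real Gaussian matrices with $k$ rows, $G_0$ being square. Then the zeros of $\det(G_0+GT(\zeta))$ in $|\zeta|<R$ converge in distribution to the points of $\gamma^{-1/2}\Gin$ in this disc.
\end{lemma}

\begin{proof}
Write $G_0=V\diag(s_j)U^\tp$, where $s_1\le\dots\le s_k$, and $U,V$ are Haar orthogonal matrices independent of each other and of $s$. We compare the functions $\det(G_0+GT(\zeta))/\det G_0$ and $\det(G_0-\sqrt\gamma\,\zeta)/\det G_0$. Both have the form
\begin{equation}\label{eq:minors}
\sum_{J\subset[k]}\det K_{JJ}(\zeta)\prod_{j\in J}s_j^{-1},
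\end{equation}
with $K=V^\tp GT(\zeta)U$ and $K=-\sqrt\gamma\,\zeta V^\tp U$ respectively. In both cases $K$ is independent of $s$, and its law is invariant under sign changes of rows. Different principal minors are thus orthogonal.

Let $|J|=t$ and $|\zeta|\le R$. In the first case $\E|\det K_{JJ}|^2=t!\,\E\det(U^\tp T^*TU)_{JJ}$, which is at most $\hs{T(\zeta)}^{2t}/\binom kt$ because the principal minors of order $t$ have the same mean. In the second case it equals $(\gamma|\zeta|^2)^t/\binom kt$. So it is at most $t!(C/k)^t$ in both cases.

Put $\alpha_j=1/(ks_j^2)$. Given $s$, the terms of \eqref{eq:minors} with $J\not\subset[p]$ have total second moment at most
\begin{equation}\label{eq:tail}
C\Big(\sum_{j>p}\alpha_j\Big)\int_0^\infty ue^{-u}\prod_j(1+Cu\alpha_j)\,\dd u .
\end{equation}
The variable $\alpha_1$ is tight \cite{Ede}. If $G'$ is $G_0$ with $p\ge2$ rows deleted, then interlacing and the mean of the inverse Wishart matrix give
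\[
\E\sum_{j>p}\alpha_j\le k^{-1}\E\tr(G'G'^\tp)^{-1}\le\frac1{p-1}.
\]
Hence the integral in \eqref{eq:tail} is tight, and \eqref{eq:tail} tends to zero in probability as $p\to\infty$, uniformly in $k$. By the mean value inequality, the terms with $J\not\subset[p]$ are then uniformly small on compact subsets of the disc.

For fixed $p$, the upper left $p\times p$ corner of $\sqrt k\,K(\zeta)$ converges in both cases to $\sqrt\gamma\,\zeta$ times a standard Gaussian matrix. For a Haar matrix this is classical. In the first case it holds because the corner of $kU^\tp\Gamma U$ tends to $\gamma I$, and because $T-\zeta T^{[1]}$ contributes a term with mean squared norm $p^2\nr{T-\zeta T^{[1]}}^2$. The two random analytic functions therefore have the same subsequential limits in distribution. These limits equal one at the origin, so Hurwitz's theorem applies. The zeros of the second function converge to $\gamma^{-1/2}\Gin$ by definition.
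\end{proof}

\section{The entries of $D$}\label{sec:D}

The $d_i$ are iid. Cram\'er's theorem \cite[Chapter VIII, Theorem 1]{Pet} states that for $0\le x=o(\sqrt n)$,
\[
\P(d_1>x)=\exp\Big(\frac{x^3}{\sqrt n}\Lambda\Big(\frac x{\sqrt n}\Big)\Big)\Big(1+O\Big(\frac{1+x}{\sqrt n}\Big)\Big)\int_x^\infty\varphi,
\]
where $\Lambda$ is analytic near zero, and similarly for the left tail. Taking differences gives, uniformly for $-3\sqrt{\log n}\le a<b\le3\sqrt{\log n}$,
\begin{equation}\label{eq:cramer}
\P(a<d_1\le b)=(1+o(1))\int_a^b\varphi+O\Big(\frac{\varphi(a)+\varphi(b)}{\sqrt n}\Big).
\end{equation}
Partitioning into short intervals whose length is much larger than $n^{-1/2}$, we deduce that if $|E|\le2\sqrt{\log n}$ and $y\sqrt n\to\infty$, then
\begin{equation}\label{eq:lorentz}
\E\frac1{(d_1-E)^2+y^2}=(1+o(1))\int\frac{\varphi(x)\,\dd x}{(x-E)^2+y^2}+o(1).
\end{equation}
If $|E|\to\infty$ and $y|E|\to0$, the last integral equals
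\begin{equation}\label{eq:asym}
(1+o(1))\frac{\pi\varphi(E)}y+O(E^{-2}).
\end{equation}
To see this, split the integral at $|x-E|=\sqrt{y/|E|}+E^{-2}$ and at $|x-E|=|E|/2$. In particular, $w(E)\sim\pi\varphi(E)$. Thus $w\asymp\varphi(E)$ on $\R$, and the hypothesis of Theorem \ref{thm:gin} says that
\[
M:=nw(E)^2\to\infty .
\]

\begin{proposition}\label{prop:D}
Suppose that $M\to\infty$ and $E\to E_\infty\in[-\infty,\infty]$. If $E_\infty$ is finite, let $\nu(\dd t)=w^{-1}\varphi(E_\infty+wt)\dd t$ with $w=w(E_\infty)$. Otherwise let $\nu(\dd t)=\dd t/\pi$.
\begin{enumerate}
\item[(a)] If $f$ is continuous and $(1+t^2)f(t)$ is bounded, then $M^{-1}\sum_jf(\mu_j/\sqrt M)\to\int f\,\dd\nu$ in probability. Moreover, $\int(1+t^2)^{-1}\dd\nu=1$ and $\gamma(E)$ converges to
\[
\gamma:=\int\frac{\dd\nu}{(1+t^2)^2}+\Big(\int\frac{t\,\dd\nu}{(1+t^2)^2}\Big)^2\Big/\int\frac{\dd\nu}{(1+t^2)^2}.
\]
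\item[(b)] Label the indices so that $|\mu_1|\le\dots\le|\mu_n|$. There is $c_0\in(0,1/2)$ such that, with high probability, $|\mu_k|\le C(1+k/\sqrt M)$ for all $k\le c_0M$.
\end{enumerate}
\end{proposition}

\begin{proof}
The probability densities $\varphi(E+wt)/(w(1+t^2))$ converge pointwise, and hence in $L^1$, to the probability density of $(1+t^2)^{-1}\nu$. The substitution $x=E+wt$ in \eqref{eq:gamma} then gives the limit of $\gamma(E)$. By \eqref{eq:cramer}, the number of points $\mu_j/\sqrt M$ in a bounded interval $B$ is binomial with mean $(\nu(B)+o(1))M$. This proves (a) for compactly supported $f$. By \eqref{eq:lorentz}, the mean of $M^{-1}\sum_j(1+\mu_j^2/M)^{-1}$ tends to one. So no mass escapes to infinity, and (a) follows.

By \eqref{eq:cramer}, for $C\le\ell\le\sqrt M$ the number of $j$ with $|\mu_j|\le\ell$ has mean at least $c\ell\sqrt M$. Chebyshev's inequality and a union bound over dyadic $\ell$ give (b).
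\end{proof}

\section{Proof of Theorems \ref{thm:poi} and \ref{thm:edge}}\label{sec:poi}

Replacing $\xi$ by $-\xi$, we may assume $E>0$. In Theorem \ref{thm:poi}, put $\ell=1/(n\varphi(E))$. Its hypotheses give $\ell\sqrt n\to\infty$ and $\ell E\to0$. In Theorem \ref{thm:edge}, put $E=b_n$ and $\ell=1/a_n$. By \eqref{eq:cramer} and independence, the points $(d_j-E)/\ell$ converge to the Poisson process in the respective statement.

Fix a large $R$ and then a small $\eta$. Outside an event of small probability, those of these points that lie in $[-2R,2R]$ are $4\eta$-separated and at distance more than $4\eta$ from $\pm R$. In the second case we may also assume that all points are at most $R$ and that $\|L\|\le2a_n$. Let $\mathcal W$ be the disc $\{|z-E|\le R\ell\}$ in the first case, and the set $\{\Re z\ge E-R\ell,\ |z|\le2a_n\}$ in the second. Let $\mathcal U$ be $\mathcal W$ with the open discs of radius $\eta\ell$ around the $d_j$ removed. Constants may now depend on $R$ and $\eta$.

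For $z\in\mathcal U$, the distance from $z$ to the $d_j$ is at least $c(|z-E|+\ell)$. We can thus cover $\mathcal U$ by discs whose doubles lie in $\{\Re z\ge E/2\}$ and have distance at least $\eta\ell/2$ from every $d_j$. We need $O(1)$ discs in the first case and $O(\log\log n)$ in the second.

With high probability, at most $n^{1-c}$ of the $d_j$ exceed $E/4$, and at least half of them lie in $[-E/4,E/4]$. On the doubled discs, $S_{[n]}=n^{-1}\sum_j|d_j-z|^{-2}$ satisfies the following bounds. In the first case,
\[
S_{[n]}\le\frac Cn\sum_j\frac1{(d_j-E)^2+\ell^2},
\]
and the right side has mean $O(n\varphi(E)^2+E^{-2})+o(1)=o(1)$ by \eqref{eq:lorentz} and \eqref{eq:asym}. In the second case, $S_{[n]}\le C/\log n+Cn^{-c}\log n$. In both cases
\[
-\Re\Sigma_{[n]}=n^{-1/2}\sum_j\Re\frac1{z-d_j}\ge\frac{c\sqrt n}E .
\]
Indeed, the terms with $d_j\le E/4$ are positive, half of all terms are at least $c/E$, and the terms with $d_j>E/4$ contribute $O(n^{(1-c)/2})$ by the Cauchy--Schwarz inequality.

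By \eqref{eq:sum}, $\E\Omega_{[n]}$ is a constant multiple of $\Sigma_{[n]}\prod_j(\mu_j-\zeta)$, so it does not vanish on the doubled discs. Apply \eqref{eq:var} and the mean value inequality on each disc, and sum over the discs. This gives
\[
\sup_{\mathcal U}\big|\Omega_{[n]}/\E\Omega_{[n]}-1\big|\to0\quad\text{in probability.}
\]
In particular, $\mathcal U$ contains no eigenvalue with high probability.

Consider a removed disc with center $d_i\in\mathcal W$, and let $I=[n]\setminus\{i\}$. The bounds above hold for $S_I$ and $\Sigma_I$ on the double of this disc. The zeros of $\E\Omega_{[n]}$ in the disc are those of $1+(\mu_i-\zeta)\Sigma_I$. On the boundary, $|(\mu_i-\zeta)\Sigma_I|\ge c\ell n/E>1$, so there is exactly one zero. By Rouch\'e's theorem, the disc contains exactly one eigenvalue $\lambda$. It is real, because the spectrum is invariant under conjugation. Since $\eta$ and $R$ are arbitrary, all claims about eigenvalues follow.

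For the eigenvector, identify $\Omega_I$ by Hodge duality with a vector in $\cH_\C$. When it is nonzero, it spans $\cN_I(\zeta)$. Its mean is a scalar multiple of
\[
\Sigma_I^{-1}\sum_{j\in I}\frac{e_i-e_j}{\mu_j-\zeta}=e_i+o(1),
\]
and the scalar is analytic and nonzero on the doubled disc. By \eqref{eq:var} with $k=1$ and the mean value inequality, $\cN_I(\zeta)$ is spanned by a vector $e_i+o(1)$, uniformly in the disc. An eigenvector for $\lambda$ has the form $v+t\one$ with $v\in\cN_I$. Applying $\one^\tp$ to the eigenvalue equation gives $t=\one^\tp Lv/(n\lambda)$. Since $\|L^\tp\one\|\le C\sqrt n$, we get $\|t\one\|\le C\|v\|/|\lambda|=o(\|v\|)$. This completes the proof. \qed

\section{Proof of Theorem \ref{thm:gin}}\label{sec:gin}

Passing to a subsequence, we may assume the setting of Proposition \ref{prop:D}, and that its conclusions hold for the values on which we condition. We label rows and columns as in part (b). Let $\eps\in(0,c_0)$ be small, and put
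\[
k_0=\lfloor c_0M\rfloor,\qquad k_1=\lfloor\eps M\rfloor,\qquad \mathbf b(\zeta)=\frac1{n-k_0}\sum_{j>k_0}\rho_j(\zeta).
\]
We have $\Pi\sum_j\mu_je_j=\sqrt n\,\Pi\sum_jd_je_j$ and $\sum_{j\le k_0}\mu_j^2\le Cn^2$. Together with \eqref{eq:good} and $\|A\|\le C$, this gives $\|\mathbf b(0)\|\le C$ with high probability. We work on this event, which depends only on the rows $j>k_0$. The coefficient of $\zeta$ in $\mathbf b$ has norm $O(n^{-1/2})$.

Fix $R\ge1$. For $k\le k_0$, a \emph{frame at level $k$} is an $n\times k$ power series $F=N+T(\zeta)$ with $\nr F<\infty$, determined by the rows $j>k$, with the following properties.
\begin{itemize}
\item The coefficients of $F$ have columns in $\cH$, the matrix $N=F(0)$ has orthonormal columns, and $N^\tp T=0$.
\item For $|\zeta|\le R$, the columns of $F(\zeta)$ span $\cN_{\{k+1,\dots,n\}}(\zeta)$.
\item On this disc, $\Omega_{[n]}$ is a nonvanishing analytic multiple of the determinant of the $k\times k$ matrix with rows $(\rho_i-\mathbf b)^\tp F$, $i\le k$.
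\end{itemize}
We write $\Gamma=(T^{[1]})^\tp T^{[1]}$ for the Gram matrix of the derivative of a frame.

\subsection{The Gram determinant}\label{sec:vol}

In this subsection and the next, $k=k_1$ and $I=\{k+1,\dots,n\}$, and constants may depend on $\eps$ unless stated otherwise. By Proposition \ref{prop:D}(a), $|\mu_j|\ge c\sqrt M$ for all $j\in I$.

\begin{lemma}\label{lem:laplace}
There are numbers $\gamma_\eps$, with $\gamma_\eps\to\gamma$ as $\eps\to0$, such that the following holds. For each fixed $\zeta\in\C$, each fixed $r>0$ and all large $n$,
\begin{gather}
Z_{I\setminus\{j\}}(\zeta)\le\frac{C}{\mu_j^2+M}\,Z_I(\zeta)\qquad(j\in I),\label{eq:ratio}\\
\Big|\frac14\sum_{\zeta^4=r^4}\log Z_I(\zeta)-\log Z_I(0)-\gamma_\eps r^2\Big|\le C.\label{eq:four}
\end{gather}
The constant $C$ does not depend on $\zeta$ or $r$.
\end{lemma}

\begin{proof}
We apply Laplace's method to \eqref{eq:int}. The function
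\[
\psi(u,\zeta)=k\log u-u+\sum_{j\in I}\log q_j
\]
is concave in $u$, and $-\partial_u^2\psi\asymp1/M$ for $u\asymp M$. Let $\nu_\eps$ be $\nu$ with the symmetric interval of mass $\eps$ removed. Then
\[
\partial_u\psi(Mv,\zeta)\to\frac\eps v-1+\int\frac{\dd\nu_\eps}{t^2+v}.
\]
The limit is strictly decreasing in $v$. It has a unique zero $v_\eps$, and $v_\eps\to1$ as $\eps\to0$. Hence the maximum $\Psi(\zeta)=\max_u\psi(u,\zeta)$ is attained at $u=(v_\eps+o(1))M$, and $e^\psi$ is concentrated there on the scale $\sqrt M$.

For all $u\ge0$ we have $q_j\ge c(\mu_j^2+M+u)$ and $\sum_I1/q_j\le C$. The sum $\sum_I(\mu_j-\zeta)/q_j$ therefore has derivative $O(1)$ in $\zeta$ and $O((M+u)^{-1/2})$ in $u$. Let $\Sigma_*$ be its value at $u=M$ and $\zeta=0$. It follows that
\[
|\beta_I(u)|+|\beta_{I\setminus\{j\}}(u)|\le C(u+M+\Sigma_*^2),
\]
and that $\beta_I(u)\asymp M+\Sigma_*^2$ for $u\asymp M$. Consequently,
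\[
n\,k!\,Z_I(\zeta)\asymp\sqrt M\,(M+\Sigma_*^2)\,e^{\Psi(\zeta)} .
\]
In the integral for $Z_{I\setminus\{j\}}$, the factor $\beta_I$ is replaced by $u\beta_{I\setminus\{j\}}/((k+1)q_j)$. This proves \eqref{eq:ratio}.

In the variables $u/M$ and $\zeta/\sqrt M$, the second and third derivatives of $\psi/M$ are bounded near the maximum. So the third derivatives of $\Psi$ in $\zeta$ are $O(M^{-1/2})$. Moreover, $\partial\bar\partial\Psi=\partial\bar\partial\psi-|\partial\partial_u\psi|^2/\partial_u^2\psi$ at the maximum, and at $\zeta=0$ this converges to
\[
\gamma_\eps:=\int\frac{v_\eps\,\dd\nu_\eps}{(t^2+v_\eps)^2}+\Big(\int\frac{t\,\dd\nu_\eps}{(t^2+v_\eps)^2}\Big)^2\Big/\Big(\frac\eps{v_\eps^2}+\int\frac{\dd\nu_\eps}{(t^2+v_\eps)^2}\Big).
\]
Clearly $\gamma_\eps\to\gamma$. The average over four points in \eqref{eq:four} removes the terms $\zeta,\bar\zeta,\zeta^2,\bar\zeta^2$ from the Taylor expansion of $\Psi$, and \eqref{eq:four} follows.
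\end{proof}

Given $\Lambda\ge1$, call $j\in I$ \emph{near} if $|\mu_j|\le\Lambda\sqrt M$, and \emph{far} otherwise. There are at most $C_\Lambda M$ near indices. By \eqref{eq:ratio} and Proposition \ref{prop:D}(a),
\begin{equation}\label{eq:far}
\limsup_{n\to\infty}\sum_{j\text{ far}}\frac{Z_{I\setminus\{j\}}(\zeta)}{Z_I(\zeta)}\le C\int_{|t|>\Lambda}\frac{\dd\nu}{1+t^2},
\end{equation}
and the right side tends to zero as $\Lambda\to\infty$.

\begin{lemma}\label{lem:quenched}
For every $\eta>0$ there is $C_\eta$ such that, for each fixed $\zeta\in\C$ and all large $n$,
\[
\P\big(C_\eta^{-1}\le V_I(\zeta)/Z_I(\zeta)\le C_\eta\big)\ge1-\eta .
\]
\end{lemma}

\begin{proof}
The upper bound is Markov's inequality. For the lower bound, expose the rows of $I$ one at a time, beginning with the far ones. Let $Y_j^-$ and $Y_j^+$ be the conditional expectations of $V_I$ just before and just after row $j$ is exposed. Let $W_j$ be the conditional expectation of $V_{I\setminus\{j\}}$ at that time.

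When $V_{I\setminus\{j\}}>0$, the squared distance in \eqref{eq:height} has the form $\|y+Px_j\|^2$. Here $P$ is an orthogonal projection of rank $k+1$ in $\cH_\C$, and $y$ and $P$ are independent of $x_j$. Its mean over $x_j$ is $h=\|y\|^2+(k+1)\sigma_j^2\ge k/2$. By Lemma \ref{lem:perm}, it differs from $h$ by $O(\sqrt h)$ in $L^4$. Average over the later rows and use the Minkowski and Cauchy--Schwarz inequalities. Conditionally on the earlier rows, $\Delta_j=Y_j^+/Y_j^--1$ is then centered and satisfies
\begin{equation}\label{eq:incr}
\|\Delta_j\|_{L^4}^2\le v_j:=CW_j/Y_j^-\le C/k .
\end{equation}
We set $v_j=\infty$ if $Y_j^-=0$.

Let $\mathbb Q$ be the probability measure with density $V_I/Z_I$. Then $\E_{\mathbb Q}v_j\le CZ_{I\setminus\{j\}}/Z_I$. Given a small $\kappa>0$, use \eqref{eq:far} to choose $\Lambda$ such that $\sum_{j\text{ far}}\E_{\mathbb Q}v_j\le\kappa^2$. Stop the martingale $Y/Z_I$ after the last far row, or earlier, just before the running sum of the $v_j$ would exceed $\kappa$. The stopped value has mean one and second moment at most $e^\kappa$. So it is within $\sqrt{2\kappa}$ of one in $L^1$. An early stop has $\mathbb Q$-probability at most $\kappa$, and hence $\P$-probability at most $\kappa+\sqrt{2\kappa}$. Therefore $Y\ge Z_I/2$ after the far rows, with probability $1-O(\sqrt\kappa)$.

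For the near rows, \eqref{eq:incr} gives $\sum\E\Delta_j^2\le C_\Lambda$ and $\sum\P(|\Delta_j|>1/2)\le C_\Lambda/M$, where the martingale is stopped if it reaches zero. Since $\log(1+\Delta)\ge\Delta-\Delta^2$ for $|\Delta|\le1/2$, Chebyshev's and Markov's inequalities bound $\sum\log(1+\Delta_j)$ below by a constant, with probability at least $1-\kappa$.
\end{proof}

\subsection{The initial frame}

\begin{proposition}\label{prop:init}
With high probability there is a frame $F=N+T$ at level $k_1$, and
\begin{equation}\label{eq:init}
\tr\Gamma\to\gamma_\eps,\qquad \hs\Gamma\to0,\qquad \nr{T-\zeta T^{[1]}}\to0
\end{equation}
in probability. Moreover, with constants independent of $\eps$, and with expectations restricted to the event that the frame exists,
\begin{equation}\label{eq:small}
\E\|N^\tp\mathbf b(0)\|^2+\max_i\E\|N_i\|^2\le C\eps^c .
\end{equation}
\end{proposition}

\begin{proof}
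Consider the map that sends $v\in\cH_\C$ to the orthogonal projection of $(\rho_j(\zeta)\cdot v)_{j\in I}$ onto $\one^\perp\subset\C^I$. It has the form $B+\zeta B'$ with $\|B'\|\le1$, and its kernel is $\cN_I(\zeta)$. As an operator onto $\one^\perp$, its Gram determinant is a constant multiple of $V_I(\zeta)$. By Lemma \ref{lem:quenched}, $B$ is onto with high probability.

Let $\cG=(B^+)^\tp B^+$. We claim that
\begin{equation}\label{eq:G}
\|\cG\|\to0\text{ in probability,}\qquad \tr\cG\text{ is tight.}
\end{equation}
The number $y^\tp\cG y$ is the minimum of $\|v\|^2$ over all $v\in\cH$ with $(\rho_j\cdot v)_{j\in I}\in y+\R\one$. Hence, for $J\subsetneq I$ and $j_0\in I\setminus J$, the block $\cG_{JJ}$ is the inverse of the Gram matrix of the projections of $\rho_j-\rho_{j_0}$, $j\in J$, onto $\cN_{I\setminus J}(0)$. In particular, $\cG_{jj}=V_{I\setminus\{j\}}/V_I$. By \eqref{eq:far}, Markov's inequality and Lemma \ref{lem:quenched}, $\sum_{j\text{ far}}\cG_{jj}$ tends to zero in probability as $n\to\infty$ and then $\Lambda\to\infty$.

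Split the near indices into at most $C_\Lambda$ blocks $J$ of size at most $c_1k$, where $c_1$ is small. The space $\cN_{I\setminus J}(0)$ is independent of the rows in $J$ and has dimension at least $k+|J|$. It contains a real $k$-dimensional subspace orthogonal to the vectors $\mu_j\Pi e_j+\rho_{j_0}$, $j\in J$. On this subspace, $\rho_j-\rho_{j_0}$ acts as $x_j$. Lemma \ref{lem:gram} thus gives $\|\cG_{JJ}\|\le2/k$ with high probability. The norm of a positive semidefinite matrix is at most the sum of the norms of its diagonal blocks, so \eqref{eq:G} follows.

Let the columns of $N$ be an orthonormal basis of $\ker B$. Put $H=-B^+B'$ and
\[
F=(1-\zeta H)^{-1}N .
\]
Then $B+\zeta B'=B(1-\zeta H)$, and the range of $H$ is orthogonal to $\ker B$. By \eqref{eq:G}, $\|H\|\to0$ and $\hs H$ is tight. It follows that $F$ is a frame with $T^{[1]}=HN$, and that the last two limits in \eqref{eq:init} hold. For the third property of a frame, note that $\Omega_{[n]}$ is a constant multiple of the determinant of $v\mapsto((B+\zeta B')v,((\rho_i-\mathbf b)\cdot v)_{i\le k})$. This map is block triangular in a basis consisting of a basis of $(\ker B)^\perp$ and the columns of $F(\zeta)$.

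The same factorization gives, for each fixed $\zeta\in\C$,
\begin{align*}
\log\frac{V_I(\zeta)}{V_I(0)}&=\log|\det(1-\zeta H)|^2+\log\det(1+T^*T)\\
&=-\Re\big(2\zeta\tr H+\zeta^2\tr H^2\big)+|\zeta|^2\tr\Gamma+o(1)
\end{align*}
in probability. Average over $\zeta^4=r^4$, and apply \eqref{eq:four} and Lemma \ref{lem:quenched} at five points. We obtain $r^2|\tr\Gamma-\gamma_\eps|\le C_\eta'$ with probability at least $1-6\eta$ for large $n$, where $C'_\eta$ does not depend on $r$. Since $r$ and $\eta$ are arbitrary, $\tr\Gamma\to\gamma_\eps$.

It remains to prove \eqref{eq:small}, and constants are now independent of $\eps$. For $k_1\le l\le k_0$, let $P_l$ be the projection onto $\cN_{\{l+1,\dots,n\}}(0)$. If the frame exists, then $P_l$ has rank $l$ for all these $l$. Let $v$ be $e_i$ or $\mathbf b(0)$, and let $g=P_l(\rho_l(0)-\mathbf b(0))$ for $l>k_1$. Then
\[
\|P_{l-1}v\|^2=\|P_lv\|^2-(P_lv\cdot g)^2/\|g\|^2 .
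\]
Condition on the rows $j>l$, with $P_l$ of rank $l$. Since $\mu_l^2\le Cl$, we have $\E\|g\|^2\le Cl$. By Lemma \ref{lem:perm} and the Paley--Zygmund inequality, $|P_lv\cdot g|\ge\|P_lv\|/2$ with probability at least $c$. Thus $\E\|P_{l-1}v\|^2\le(1-c/l)\|P_lv\|^2$. Multiplying these bounds gives \eqref{eq:small}.
\end{proof}

\subsection{Exposing one block}

From now on, constants may depend on $R$ but not on $\eps$. Let $F=N+T$ be a frame at level $k\le k_1$ with
\begin{equation}\label{eq:apriori}
\nr T^2\le4R^2(\gamma+1)+1 .
\end{equation}
Define
\begin{gather*}
m=\big\lceil k\big(\sqrt{k/M}+k^{-1/10}\big)\big\rceil,\qquad\theta=m/k,\qquad J=\{k-m+1,\dots,k\},\\
\delta=\sqrt\theta+\nr{\mathbf b^\tp F}+m^{-1/2}\nr{F_J}.
\end{gather*}
Then $\delta\le C$, and Proposition \ref{prop:D}(b) gives $\max_{i\in J}\mu_i^2\le Cm\theta$. We condition on the rows $j>k$.

\begin{lemma}\label{lem:block}
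Suppose that $\theta$ is smaller than a suitable constant. There is an event $\mathcal E$ of probability $1-O(\theta^2)$, depending on the rows in $J$, on which there is a frame $F'=F\Theta=N'+T'$ at level $k-m$ with
\begin{equation}\label{eq:cons}
\begin{gathered}
|\tr\Gamma'-\tr\Gamma|\le C\theta\delta,\qquad \hs{\Gamma'}^2\le\hs\Gamma^2+C\theta\delta,\\
\nr{T'-\zeta T'^{[1]}}^2\le\nr{T-\zeta T^{[1]}}^2+C\theta\delta .
\end{gathered}
\end{equation}
For every fixed power series $K$ with $k$ columns,
\begin{equation}\label{eq:contract}
\E\big[\nr{K\Theta}^4;\mathcal E\big]\le(1-\theta)^2e^{C\theta\delta}\nr K^4 .
\end{equation}
\end{lemma}

\begin{proof}
Let $X$ have rows $x_i^\tp$, $i\in J$. The rows $(\rho_i-\mathbf b)^\tp F$, $i\in J$, form the $m\times k$ matrix
\[
XF-\diag(\mu_i-\zeta)_{i\in J}F_J-\one\,\mathbf b^\tp F=G+h(\zeta),\qquad h(0)=0 .
\]
By the definition of $\delta$,
\begin{equation}\label{eq:mean}
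\|G-XN\|+\nr{h-XT}\le C\sqrt m\,\delta .
\end{equation}

We use three estimates, each valid with probability $1-O(\theta^2)$. The first is Lemma \ref{lem:gram}, which together with \eqref{eq:mean} gives
\begin{equation}\label{eq:GG}
\|GG^\tp-kI\|\le Ck\sqrt\theta .
\end{equation}
The second holds for fixed power series $U,U'$ with columns in $\cH$:
\begin{equation}\label{eq:lln}
\begin{gathered}
\big|\nr{XU}^2-m\nr U^2\big|\le Cm\sqrt\theta\,\nr U^2,\\
\nr{U^\tp X^\tp XU'-mU^\tp U'}\le Cm\sqrt\theta\,\nr U\nr{U'} .
\end{gathered}
\end{equation}
This is Chebyshev's inequality for sums of $m$ independent terms, using Lemma \ref{lem:perm} and $1/(m\theta)\le\theta^2$. The third is
\begin{equation}\label{eq:cross}
\nr{XTN^\tp X^\tp}^2\le mk\sqrt\theta .
\end{equation}
Indeed, since $N^\tp T=0$, every entry of $XT^{[l]}N^\tp X^\tp$ is centered, and its $L^8$ norm is $O(\hs{T^{[l]}})$ by Lemma \ref{lem:perm}. The left side of \eqref{eq:cross} thus has $L^4$ norm $O(m^2)=O(mk\theta)$, and Markov's inequality applies. We let $\mathcal E$ be the event on which \eqref{eq:GG} and \eqref{eq:cross} hold, together with the finitely many instances of \eqref{eq:lln} used below to prove \eqref{eq:cons}.

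On $\mathcal E$ we have $\nr h\le C\sqrt m$ and $\nr{hG^+}\le C\sqrt\theta$. Let the columns of $O$ be an orthonormal basis of $\ker G$. Put $P=G^+G=I-OO^\tp$ and
\[
\Theta=O-G^+(I+hG^+)^{-1}hO .
\]
Then $(G+h)\Theta=0$, and $(G+h)G^+=I+hG^+$ is invertible on the disc. The determinant of $[G^+,\Theta]$ is a nonzero constant, and $O^\tp\Theta=I$. Hence $F'=F\Theta$ is a frame, with $N'=NO$.

\emph{The action of $\Theta$.} Fix $K$, and suppose that \eqref{eq:lln} holds for $U=NK^\tp$ and $U'=T$. By \eqref{eq:mean}, $\nr{KG^\tp}=(1+O(\delta))\sqrt m\,\nr K$. By \eqref{eq:GG},
\begin{equation}\label{eq:KP}
\nr{KP}^2=(1+O(\delta))\theta\nr K^2 .
\end{equation}
Since $N^\tp T=0$, \eqref{eq:mean} and \eqref{eq:lln} also give $\nr{KG^\tp h}\le Cm\delta\nr K$. Replacing $G^+(I+hG^+)^{-1}$ by $G^\tp/k$ in $K\Theta$ causes an error $O(\theta^{3/2}\nr K)$. Therefore
\begin{equation}\label{eq:KTheta}
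\nr{K\Theta-KO}\le C\theta\delta\nr K,\qquad \nr{K\Theta}^2=(1-\theta+O(\theta\delta))\nr K^2 .
\end{equation}
If \eqref{eq:lln} fails for this $K$, which has probability $O(\theta^2)$, we still have $\nr{K\Theta}\le C\nr K$ on $\mathcal E$. This proves \eqref{eq:contract}.

\emph{The new derivative.} We have
\[
T'=T\Theta-NG^+(I+hG^+)^{-1}hO,
\]
and the two terms have orthogonal column spaces. By \eqref{eq:KTheta}, the first is $TO+O(\theta\delta)$ in the norm $\nr\cdot$. By \eqref{eq:mean}, the second is $NG^+XTO+O(\sqrt\theta\,\delta)$.

Let $U$ be either $\zeta T^{[1]}$ or $T-\zeta T^{[1]}$. By \eqref{eq:KP}, $\nr{UO}^2=(1-\theta)\nr U^2+O(\theta\delta)$. By \eqref{eq:mean}, \eqref{eq:GG} and \eqref{eq:cross},
\[
\nr{XUP}^2\le Ck^{-1}\nr{XTG^\tp}^2\le Cm\sqrt\theta .
\]
So \eqref{eq:GG} and \eqref{eq:lln} give $\nr{G^+XUO}^2=\theta\nr U^2+O(\theta^{3/2})$. The loss $\theta\nr U^2$ in the first term cancels the gain in the second. This proves the first and third bounds in \eqref{eq:cons}.

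Finally, comparing coefficients of $\zeta$ gives
\[
\Gamma'=O^\tp\big(\Gamma+(h^{[1]})^\tp(GG^\tp)^{-1}h^{[1]}\big)O .
\]
By \eqref{eq:mean}, \eqref{eq:GG} and \eqref{eq:lln}, this equals $(1+\theta)O^\tp\Gamma O+O(\theta\delta)$ in Hilbert--Schmidt norm. Apply \eqref{eq:KP} to $K=\Gamma$ and to $K=T^{[1]}$. Since $\hs{P\Gamma P}\le\tr P\Gamma P\le C\theta$, we get
\[
\hs{O^\tp\Gamma O}^2=\hs\Gamma^2-2\hs{\Gamma P}^2+\hs{P\Gamma P}^2\le(1-2\theta)\hs\Gamma^2+C\theta\delta .
\]
This gives the second bound in \eqref{eq:cons}.
\end{proof}

\subsection{Completion of the proof}

Fix a small $\alpha>0$ and a large integer $k_*$. Starting from the frame of Proposition \ref{prop:init}, apply Lemma \ref{lem:block} repeatedly until the level is at most $k_*$. Abandon the procedure if one of the events $\mathcal E$ fails, or if the next block would raise the sum of the numbers $\theta\delta$ above $\alpha$. When $\alpha$ and $\eps$ are small and $k_*$ is large, \eqref{eq:init} and \eqref{eq:cons} ensure that \eqref{eq:apriori} holds throughout, and $\theta$ is small at every step.

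The levels are deterministic, and the values of $\theta$ over any dyadic range of levels have sum $O(1)$. Hence
\[
\sum\theta^{3/2}\le C\big(\eps^{1/4}+k_*^{-1/20}\big).
\]
Each row $F_i$, and also $\mathbf b^\tp F$, is updated by right multiplication with $\Theta$. Let $K_{(k)}$ be one of these row vectors at level $k$. The factors $1-\theta$ multiply to $k/k_1$, and $\delta$ is known before the block is exposed. Thus \eqref{eq:contract} gives, conditionally on the initial frame,
\begin{equation}\label{eq:decay}
\E\big[\nr{K_{(k)}}^4;\ \text{level $k$ is reached}\big]\le C(k/k_1)^2\nr{K_{(k_1)}}^4 .
\end{equation}
On an event of high probability, \eqref{eq:init} and \eqref{eq:small} give $\E\nr{K_{(k_1)}}^2\le C\eps^c+o(1)$. So the expectation of $\delta-\sqrt\theta$ at level $k$ is at most $C(k/k_1)^{1/2}(\eps^c+o(1))$. Summing over the blocks and using Markov's inequality, we find that the procedure is abandoned with probability at most
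\begin{equation}\label{eq:fail}
C\alpha^{-1}\big(\eps^c+k_*^{-1/20}\big)+o(1).
\end{equation}

Otherwise we reach a frame $F=N+T$ at a level $k\in[k_*/2,k_*]$. By \eqref{eq:init} and \eqref{eq:cons},
\begin{equation}\label{eq:final}
|\tr\Gamma-\gamma_\eps|+\|\Gamma\|^2+\nr{T-\zeta T^{[1]}}^2\le C\alpha+o(1).
\end{equation}
The initial frame has $\sum_i\nr{F_i}^4\le Ck_1$. By \eqref{eq:decay}, the final frame therefore has $\E\sum_i\nr{F_i}^4\le Ck_*^2/k_1$, and similarly for $\mathbf b^\tp F$. Since $k_1\to\infty$,
\begin{equation}\label{eq:deloc}
\max_i\nr{F_i}+\nr{\mathbf b^\tp F}\to0\quad\text{in probability.}
\end{equation}

The nontrivial eigenvalues with $|\zeta|<R$ are the zeros of the determinant whose rows are
\[
x_i^\tp F-(\mu_i-\zeta)F_i-\mathbf b^\tp F,\qquad i\le k .
\]
Here $|\mu_i|\le C$ for large $n$, so the last two terms tend to zero by \eqref{eq:deloc}. Condition on $F$. The functions $x_i^\tp F$ are independent and have bounded second moment in $\nr\cdot$, so they are tight on the open disc. By \eqref{eq:deloc}, the last part of Lemma \ref{lem:perm} and the Cram\'er--Wold device, their Taylor coefficients are asymptotically jointly Gaussian.

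Hence the $k\times k$ matrix function has the same subsequential limits in distribution as $GN+GT(\zeta)$, where $G$ is a standard Gaussian $k\times n$ matrix. The matrix $GN$ is standard Gaussian, and it is independent of $GT$ because $N^\tp T=0$. In particular, the limiting determinants do not vanish identically. By Hurwitz's theorem, the two zero processes have the same subsequential limits.

Now let $n\to\infty$, then $\eps\to0$ and $k_*\to\infty$, and finally $\alpha\to0$. The probability \eqref{eq:fail} tends to zero. By \eqref{eq:final} and Lemma \ref{lem:gauss}, the points $\sqrt n\,(\lambda_j-E)$ in the disc converge to those of $\gamma^{-1/2}\Gin$. Since $R$ is arbitrary and $\gamma(E)\to\gamma$, this proves the convergence of the point process.

Let $u$ be a unit eigenvector whose eigenvalue has $|\zeta|\le R$. Then $\Pi u\in\cN_{[n]}(\zeta)$, so $\Pi u=F(\zeta)y$ for some $y\in\C^k$. Since $y=N^\tp\Pi u$, we have $\|y\|\le1$. Therefore
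\[
\|u\|_\infty\le n^{-1/2}+C\max_i\nr{F_i},
\]
which tends to zero by \eqref{eq:deloc}. This completes the proof of Theorem \ref{thm:gin}. \qed

\end{document}
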